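\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\be}{\mathbf{E}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Stochastic heat equations with long memory]{Stochastic heat equations with long memory noises:\\ localization in every dimension\\ and the threshold for weak disorder}
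\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the typical large time behavior of the Stratonovich equation $\frac{\partial u}{\partial t}=\frac12\Delta u+\theta u\dot W$ on $\R^d$, where $\dot W$ is Gaussian with covariance $\gamma(t-s)\Lambda(x-y)$ and $\gamma$ is convex with polynomial decay. Suppose that $\gamma$ is not integrable. Then, for every $d$ and every $\theta>0$, and however fast $\Lambda$ decays, the mass of the solution concentrates on a single island of polylogarithmic radius, the associated polymer follows a single corridor of bounded width, and the fluctuations of $\log u$ diverge. If $\gamma$ is integrable, $d\ge3$ and $\Lambda$ has short range, all three properties fail for small $\theta$. Thus the weak disorder phase exists exactly when $\int_0^\infty\gamma(t)\,dt<\infty$. This differs from the threshold predicted by power counting.
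\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the shape, at large times, of a typical solution to the stochastic heat equation
\begin{equation}\label{she}
\frac{\partial u}{\partial t}=\frac12\Delta u+\theta\,u\dot W,\qquad t>0,\ x\in\R^d .
\end{equation}
Here $\theta>0$, the product is of Stratonovich type, and $\dot W$ is a centered Gaussian noise with
\[
\be[\dot W_{t,x}\dot W_{s,y}]=\gamma(t-s)\,\Lambda(x-y),
\]
where $\gamma$ and $\Lambda$ are nonnegative and nonnegative definite. We say that the noise has \emph{long memory} if $\int_0^\infty\gamma(t)\,dt=\infty$. The main example is $\gamma(t)=|t|^{-\beta}$ with $0<\beta<1$, that is, a noise which is fractional in time with Hurst parameter $1-\beta/2$.

Hu, Huang, Nualart and Tindel \cite{HHNT} solved \eqref{she} by a Feynman-Kac formula for general $\gamma$ and $\Lambda$. For covariances of power type they also found the order of growth of the moments of $u$; see \cite{CHSX} for exact constants. This growth is known as intermittency, and it is usually read as a sign that the mass of $u$ lies on a few high peaks. But moments are governed by extremely unlikely noises, and they leave open the following questions about a typical one.

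\smallskip\noindent$\bullet$ Does the mass of $u(t,\cdot)$ really gather in small regions, and if so, in how many?

\smallskip\noindent$\bullet$ The Feynman-Kac formula defines a directed polymer. Do two independent polymer paths in the same noise stay together?

\smallskip\noindent$\bullet$ The function $\log u$ solves the KPZ equation. Is this interface rough, or do its fluctuations remain bounded?

\smallskip
For noises which are independent in time, the answers depend on a phase transition. If $d\ge3$, $\theta$ is small and $\Lambda$ has short range, there is a \emph{weak disorder} phase, in which the polymer spreads out and the interface is smooth \cite{IS,Bo}. For $\Lambda(x)\asymp|x|^{-\eta}$ at infinity, Lacoin \cite{La} showed that this phase survives if $\eta>2$ and disappears if $\eta<2$, in agreement with power counting. Recent work on spatial correlations includes \cite{BeC,CRW,COTX}. In strong disorder the endpoint distribution has macroscopic atoms \cite{CH,CSY}, and in fact almost all of its mass lies on such atoms \cite{BC,BM}. A pathwise statement is given in \cite{Ba}. That one region should carry the mass is the favorite region conjecture (see \cite{Co}), which was established for integrable one-dimensional models in \cite{CN,DZ}.

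Time correlations remove the Markov and martingale structure on which those results rest. Weak disorder was obtained in \cite{GRZ,DGRZ} when $\gamma$ and $\Lambda$ have compact support. Some polynomial tails are allowed in \cite{Mu}, which concerns the polymer averaged over the noise. For a fractional noise on the lattice, the growth of $\log u$ is estimated in \cite{KMV}. We are not aware of a localization theorem for noises whose time correlations decay polynomially.

There is, however, a prediction. If $\gamma(t)=|t|^{-\beta}$ and $\Lambda$ is integrable, a diffusive rescaling of space by a factor $R$ multiplies $\theta^2$ by $R^{4-2\beta-d}$. This power counting, which underlies the renormalization group analysis of Medina, Hwa, Kardar and Zhang \cite{MHKZ}, suggests a weak disorder phase whenever $d>4-2\beta$. We show that there is no such phase in any dimension, and we locate the true threshold. The results are as follows.

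\begin{itemize}
\item[(i)] Assume long memory and Hypothesis \ref{hyp} below, which covers fractional noise in time with each of the spatial kernels (Riesz, Bessel, fractional) of \cite{HHNT}, as well as kernels of compact support. For every $d\ge1$ and every $\theta>0$, two polymer paths stay within a \emph{bounded} distance of each other for a fraction of time arbitrarily close to one (Theorem \ref{thm:loc}).

\item[(ii)] Under the same assumptions, at every large time $t$, all but a vanishing fraction of the mass of $u(t,\cdot)$ lies with high probability in \emph{one} ball, whose radius is a power of $\log t$. This holds for compactly supported initial data, and for flat data seen through any window of polynomial size (Corollary \ref{cor:island}).

\item[(iii)] Under the same assumptions, $\log u(t,x)$ is not tight under any centering. The KPZ interface is therefore rough in every dimension (Theorem \ref{thm:loc}).

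\item[(iv)] If $\gamma$ is integrable, $\Lambda\in L^\infty\cap L^p$ for some $1\le p<d/2$, and $\theta$ is small, then weak disorder holds and (i), (ii), (iii) all fail (Theorem \ref{thm:weak}). No rate of decay of $\gamma$ beyond integrability is required.
\end{itemize}
Together these statements give a sharp criterion for the existence of weak disorder (Theorem~\ref{thm:phase}).

Let us explain why power counting fails. A polymer path pauses in a small ball for a time $T$ with probability at least $e^{-CT}$. So it makes such a pause in most stretches of length $e^{C'T}$, and $O(T)$ bits suffice to say when and where. During the pause the path collects a Gaussian energy whose variance is of order $T\int_0^T\gamma$. Under long memory this is much larger than $T$. Gaussian integration by parts shows that if a second path avoided the place of the pause, the energy collected there would be of the order of its variance. A choice involving only $O(T)$ bits cannot bias a Gaussian variable so strongly. Hence the two paths share nearly all of these pauses.

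Integration by parts is a classical way to study overlaps \cite{CH}. Here it is applied in a direction of the noise which depends on the sampled path. The mechanism is related to the observation of Vargas \cite{Va} that, for independent weights, heavy tails force atoms. The proof of (iii) is in the spirit of the anti-concentration bounds for Gaussian maxima in \cite{CCK}. Other borrowed tools are credited where they are used.

The paper is arranged as follows. Section \ref{sec:prelim} describes the noise and the polymer measure. Section \ref{sec:energy} bounds the energy of a path in terms of its entropy. Section \ref{sec:loc} proves (i), (ii) and (iii). Section \ref{sec:weak}, which is independent of Sections \ref{sec:energy} and \ref{sec:loc}, proves (iv) and concludes with the phase diagram.

\medskip\noindent\textbf{Notations.}
We write $p_t$ for the heat kernel on $\R^d$. Wiener measure with starting point $x$, or with starting law $\nu$, is denoted by $P_x$ or $P_\nu$, its expectation by $E_x$ or $E_\nu$, and the canonical path by $f$. The starting time will be clear from the context. For $x\in\R^d$, $\lfloor x\rfloor\in\Z^d$ is taken coordinatewise. Constants $c,C$ may change from line to line. They depend only on $d$, the covariance and the number $A$ of Definition \ref{def:bd}.

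\section{Preliminaries}\label{sec:prelim}

\subsection{The noise}
Let $W$ be the centered Gaussian family with covariance
\[
\be[W(\varphi)W(\varphi')]=\int\varphi(s,x)\varphi'(s',x')\gamma(s-s')\Lambda(x-x')\,dx\,dx'\,ds\,ds' .
\]
Until Theorem \ref{thm:phase} we absorb $\theta^2$ into $\Lambda$. Let $\mu$ be the spectral measure of $\Lambda$. The function $\Lambda_1=\Lambda*p_1$ is smooth, nonnegative and nonnegative definite, so that
\begin{equation}\label{L1}
0\le\Lambda_1(x)\le\Lambda_1(0),\qquad \Lambda_1(x)\ge(1-C|x|^2)\Lambda_1(0).
\end{equation}

\begin{hypothesis}\label{hyp}
The function $\Lambda$ is nonzero, and the following conditions hold.
\begin{itemize}
\item[(a)] For some $\beta\in(0,1)$ we have $\gamma(t)\le C|t|^{-\beta}$ and $\int_{\R^d}(1+|\xi|^{2-2\beta})^{-1}\mu(d\xi)<\infty$.
\item[(b)] The function $\gamma$ is even, and convex on $(0,\infty)$.
\item[(c)] $\Lambda_1(x)\to0$ as $|x|\to\infty$.
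\end{itemize}
\end{hypothesis}

Condition (a) is Hypothesis 4.1 of \cite{HHNT}. It is assumed throughout the paper.

\begin{example}
Take $\gamma(t)=|t|^{-\beta}$. Condition (c) holds whenever $\mu$ has a density. So Hypothesis \ref{hyp} holds for the Riesz kernel $|x|^{-\eta}$ with $0<\eta<\min(d,2-2\beta)$, and for the Bessel and fractional kernels in the range allowed by (a). It also holds for every bounded $\Lambda$ which vanishes at infinity. For such $\Lambda$ one may equally take $\gamma(t)=(1+|t|)^{-b}$ with any $b>0$, and the memory is long exactly when $b\le1$.
\end{example}

Under (b) we have P\'olya's representation
\[
\gamma(t)=\int_0^\infty(1-|t|/S)_+\,\pi(dS),\qquad \pi(dS)=S\,\gamma''(dS).
\]
Let $\gamma_0$ be the part of this integral coming from $S\in(0,1]$, and for $m\ge1$ let $\gamma_m$ be the part coming from $S\in(2^{m-1},2^m]$. Each $\gamma_m$ is nonnegative and nonnegative definite. Since $\pi((2^{m-1},\infty))\le2\gamma(2^{m-2})$, we have for all $m\ge0$
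\begin{equation}\label{gm}
\gamma_m(t)=0\ \text{ for }|t|\ge2^m,\qquad 2^{m\beta}\gamma_m(t)\le C|t|^{-\beta}\ \text{ for }|t|\le1 .
\end{equation}
We realize the noise as $W=\sum_{m\ge0}W_m$, where the $W_m$ are independent and have covariances $\gamma_m\otimes\Lambda$. Conditioning on $W$ will always mean conditioning on all the $W_m$. We also set
\begin{equation}\label{G}
G(T)=\int_{(0,T]}S\,\pi(dS),\qquad\text{so that}\qquad \lim_{T\to\infty}G(T)=\int_\R\gamma(t)\,dt .
\end{equation}

\subsection{The polymer measure}
For a bounded interval $I$ and a path $f$, let
\[
H_I(f)=\lim_{\ep\downarrow0}\int_I\int_{\R^d}p_\ep(f_s-y)\,W(ds,dy).
\]
We use the following facts from \cite[Proposition 4.2, Theorems 4.6 and 5.3]{HHNT}, valid under (a). If $f$ is a Brownian motion independent of $W$, the limit exists in $L^2$ and has finite exponential moments of all orders. Given $f$, it is centered Gaussian with variance $\int_I\int_I\gamma(s-s')\Lambda(f_s-f_{s'})\,ds\,ds'$. For bounded continuous $u_0$, a mild solution of \eqref{she} is
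\[
u(t,x)=E_x\big[u_0(f_t)\exp H_{[0,t]}(f_{t-\cdot})\big].
\]
We fix jointly measurable versions of the $H_I$, which depend only on $f|_I$ and are almost surely additive in $I$. Define $H^m_I$ in the same way from $W_m$, so that $H_I=\sum_mH^m_I$ almost surely. By \eqref{gm} and the exponential integrability for the time covariance $|t|^{-\beta}$,
\begin{equation}\label{expm}
\sup_{m\ge0}\ \be\,E_0\exp\big(\lambda\,2^{m\beta/2}|H^m_{[0,1]}|\big)<\infty\qquad\text{for every }\lambda>0 .
\end{equation}

\begin{definition}\label{def:bd}
Let $A\ge1$ and $t\ge2$. \emph{Boundary data of size $A$} consist of a $1$-Lipschitz function $\psi$ on $\R^d$ and a probability measure $\nu$ with $\int e^{|x|/t^A}\nu(dx)\le t^A$. The \emph{polymer measure} is the probability measure
\[
\M_t(df)=\frac1{Z_t}\exp\big(H_{[0,t]}(f)+\psi(f_t)-\psi(f_0)\big)P_\nu(df).
\]
We denote by $B$ and $B'$ two paths which, given $W$, are independent with law $\M_t$. The symbols $\bp$ and $\be$ refer to the noise and to these paths together.
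\end{definition}

Given $W$, the path $B$ is a Markov process. Two choices of data connect $\M_t$ with \eqref{she}.

\smallskip\noindent\emph{(D1)} Take $\nu=\delta_0$ and $\psi=0$. Reversing time in the noise shows that $Z_t$ has the law of $u(t,x)$ for $u_0=1$.

\smallskip\noindent\emph{(D2)} Let $u_0\ge0$ be bounded, continuous and nonzero. Take $\psi(x)=-|x|/R$ and $\nu(dx)\propto u_0(x)e^{\psi(x)}dx$. By reversibility of Brownian motion, the law of $f_t$ under $\M_t$ has a density proportional to $u(t,x)e^{-|x|/R}$. For large $t$ these data have a fixed size if $1\le R\le t^{A'}$ with $A'$ fixed, or if $R=\infty$ and $u_0$ has compact support.

\smallskip
In Sections \ref{sec:energy} and \ref{sec:loc} we take $t$ to be an integer. For general $t$ one replaces the unit of time by $t/\lfloor t\rfloor\in[1,2)$, which affects only the constants.

\subsection{Elements of entropy}
We write $\KL$ for relative entropy and $\Ent$ for the Shannon entropy of a discrete random variable. Besides the chain rule, we need three standard inequalities.

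\smallskip\noindent\emph{(i) Variational inequality.} For probability measures $\rho,\rho_0$ and a function $\Phi\ge0$,
\begin{equation}\label{DV}
\int\Phi\,d\rho\le\KL(\rho\,\|\,\rho_0)+\log\int e^\Phi d\rho_0 .
\end{equation}

\smallskip\noindent\emph{(ii) Selection bias} (see for instance \cite{RZ}). Let $(\xi_l)$ be a countable family of nonnegative random variables with $\be e^{\xi_l}\le e^\kappa$. Let $\Xi$ be a random index, which may depend on this family in any way. Then
\begin{equation}\label{sel}
\be\,\xi_\Xi\le\kappa+\Ent(\Xi).
\end{equation}
Indeed, with $p(l)=\bp(\Xi=l)$ we have $p(\Xi)e^{\xi_\Xi}\le\sum_lp(l)e^{\xi_l}$, and it remains to take logarithms and use Jensen's inequality. For centered Gaussian variables $g_l$ of variance at most $\sigma^2$, applying \eqref{sel} to $\lambda|g_l|$ and optimizing in $\lambda$ gives
\begin{equation}\label{selG}
\be|g_\Xi|\le\sigma\sqrt{2\Ent(\Xi)+2\log2}.
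\end{equation}

\smallskip\noindent\emph{(iii) Lattice variables.} If $z$ takes values in $\Z^d$, comparison with a law proportional to $(1+|z|)^{-d-1}$ gives
\begin{equation}\label{lat}
\Ent(z)\le C\,\be\log(2+|z|).
\end{equation}

\section{Energy estimates}\label{sec:energy}

In this section we assume Hypothesis \ref{hyp}. Under long memory the moments of $Z_t$ grow faster than exponentially, so they give no useful control on the polymer. We use entropy instead. The first estimate applies to any path, however it depends on the noise.

\begin{proposition}\label{prop:energy}
Let $1\le a<t$ be integers and $n=t-a$. Let $X$ be a random continuous path on $[a-1,t]$, defined jointly with $W$. Suppose that
\[
K=K(X)=\be\,\KL\big(\Law(X\mid W,X_{a-1})\,\|\,P_{X_{a-1}}\big)
\quad\text{and}\quad
\cE=\be\log(2+|X_{a-1}|)
\]
are finite. Set $D_i(X)=\sup_{i\le s\le i+1}|X_s-X_i|$. Then
\begin{equation}\label{D}
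\sum_{i=a-1}^{t-1}\be D_i(X)\le\frac K8+Cn,\qquad \sum_{i=a-1}^{t-1}\be D_i(X)^2\le C(K+n),
\end{equation}
and
\begin{equation}\label{Hb}
\sum_{i=a}^{t-1}\be\,|H_{[i,i+1]}(X)|\le\frac K8+Cn+Cn^{1-\beta/2}\cE .
\end{equation}
\end{proposition}

\begin{proof}
By the chain rule $K=\sum_{i=a-1}^{t-1}k_i$, where $k_i$ is the mean relative entropy, with respect to $P_{X_i}$, of $X|_{[i,i+1]}$ given $W$ and $X|_{[a-1,i]}$. We obtain \eqref{D} by applying \eqref{DV} conditionally to $8D_i$ and to $cD_i^2$, with $c$ small.

Since $K<\infty$, for $i\ge a$ the law of $(W,X|_{[i,i+1]})$ is absolutely continuous with respect to the product of the law of $W$ and $\int P_y\,dy$. So the energies in \eqref{Hb} are well defined, and they are the sums of their components $H^m$. Put $\vartheta_m=c_02^{m\beta/2}$, with $c_0$ so large that $\sum_m\vartheta_m^{-1}\le1/32$. We fix $m$ in the first two steps.

\smallskip\noindent\textit{Step 1: Reduction to local functionals of the noise.}
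Let $w$ be the probability density proportional to $(1+|y|)^{-d-1}$, and define
\[
Y_i(y)=E_y\exp\big(\vartheta_m|H^m_{[i,i+1]}|\big),\qquad \Psi_i(z)=\log\int_{\R^d}w(y-z)Y_i(y)\,dy ,
\]
where the Brownian motion starts from $y$ at time $i$. Then $\Psi_i\ge0$, and by \eqref{expm} and stationarity $\be e^{2\Psi_i(z)}\le C$, uniformly in $m,i,z$. Apply \eqref{DV} to the law of $X|_{[i-1,i+1]}$ given $W$ and $X|_{[a-1,i-1]}$. This gives
\[
\vartheta_m\be|H^m_{[i,i+1]}(X)|\le k_{i-1}+k_i+\be\log\int_{\R^d}p_1(y-X_{i-1})Y_i(y)\,dy .
\]
For all $x,y,z$ we have $p_1(y-x)\le C(1+|x-z|)^{d+1}w(y-z)$. Hence the last logarithm is at most
\begin{equation}\label{anyz}
\Psi_i(z)+C\log(2+|X_{i-1}-z|),
\end{equation}
for any choice of $z$, random or not.

Let $S=\min(2^m,n)$. Split the indices $a,\dots,t-1$ into $N=\lceil n/S\rceil$ consecutive groups of $S$ indices, the last one possibly shorter. If group $j$ begins at $i_j$, we use \eqref{anyz} throughout this group with $z=z_j:=\lfloor X_{i_j-1}\rfloor$. Write $j(i)$ for the group of $i$ and $\Theta=2+K/n$. Each $D_{i'}$ enters the obvious bound on $|X_{i-1}-z_{j(i)}|$ for at most $S$ values of $i$. So Jensen's inequality and \eqref{D} yield
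\[
\sum_i\be\log(2+|X_{i-1}-z_{j(i)}|)\le Cn\log(S\Theta).
\]
Consequently
\begin{equation}\label{step1}
\vartheta_m\sum_i\be|H^m_{[i,i+1]}(X)|\le2K+Cn\log(S\Theta)+\be\sum_i\Psi_i(z_{j(i)}).
\end{equation}

\smallskip\noindent\textit{Step 2: The bias of the local functionals.}
For a deterministic sequence $(z_j)$, set $\xi_j=S^{-1}\sum_{i:\,j(i)=j}\Psi_i(z_j)$. By convexity $\be e^{2\xi_j}\le C$. If $N>1$ then $S=2^m$, so by \eqref{gm} the $\xi_j$ with even $j$ are independent, and so are those with odd $j$. The Cauchy-Schwarz inequality gives $\be\exp(\sum_j\xi_j)\le C^N$.

For the random sequence $(z_j)$ of Step 1, we apply \eqref{lat} to $z_1$ and to the increments $z_{j+1}-z_j$. Using Jensen's inequality and \eqref{D} again,
\[
\Ent(z_1,\dots,z_N)\le C\cE+CN\log(S\Theta).
\]
Since $NS\le2n$, inequality \eqref{sel} now yields
\begin{equation}\label{step2}
\be\sum_i\Psi_i(z_{j(i)})\le CS\cE+Cn\log(S\Theta).
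\end{equation}

\smallskip\noindent\textit{Step 3: Summation over $m$.}
We have $\sum_m\vartheta_m^{-1}\min(2^m,n)\le Cn^{1-\beta/2}$ and $\sum_m(m+1)\vartheta_m^{-1}<\infty$. By \eqref{step1} and \eqref{step2}, the left side of \eqref{Hb} is therefore at most
\[
\frac K{16}+Cn\log(2+K/n)+Cn^{1-\beta/2}\cE .
\]
The middle term is at most $K/16+C'n$, which proves \eqref{Hb}.
\end{proof}

We now apply this to the polymer. We need a bound on short final intervals as well as on the whole of $[0,t]$. For $1\le n\le t$ let
\[
K_n=\be\,\KL\big(\Law(B|_{[t-n,t]}\mid W,B_{t-n})\,\|\,P_{B_{t-n}}\big).
\]
By the Markov property and the chain rule, $K_n$ is nondecreasing in $n$. Moreover $K_t\le K_*:=\be\,\KL(\M_t\|P_\nu)$.

\begin{proposition}\label{prop:KL}
For large $t$, uniformly over boundary data of size $A$, we have
\[
\sup_{s\le t}\be|B_s|\le t^C,\qquad K_n\le Cn\quad\text{for }(\log t)^{2/\beta}\le n\le t .
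\]
\end{proposition}

\begin{proof}
\textit{Step 1: The whole interval.}
Let $U(f)=H_{[0,t]}(f)+\psi(f_t)-\psi(f_0)$. Since $U$ has all exponential moments, $K_*$ is finite and equals $\be U(B)-\be\log Z_t$. By Jensen's inequality $\be\log Z_t\ge-\sqrt{dt}$. By \eqref{DV},
\[
\be|H_{[0,1]}(B)|\le\frac{K_*}8+C,\qquad \be|B_0|\le t^A(K_*+A\log t).
\]
We bound the rest of $U(B)$ by Proposition \ref{prop:energy} with $a=1$, using $|\psi(B_t)-\psi(B_0)|\le\sum_iD_i(B)$. This gives
\[
K_*\le\frac38K_*+Ct+Ct^{1-\beta/2}\big(\log t+\log(2+K_*)\big),
\]
and hence $K_*\le Ct$. Together with \eqref{D}, this proves the first claim.

\smallskip\noindent\textit{Step 2: Final intervals.}
Let $(\log t)^{2/\beta}\le n\le t-1$ and $a=t-n$. Suppose that $X$ is a path on $[a-1,t]$ with $X_{a-1}=B_{a-1}$. Then $\cE\le C\log t\le Cn^{\beta/2}$, and \eqref{Hb} implies
\begin{equation}\label{Hshort}
\be|H_{[a,t]}(X)|\le\frac{K(X)}8+Cn .
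\end{equation}
Set $U_a(f)=H_{[a,t]}(f)+\psi(f_t)-\psi(f_a)$. Given $W$ and $B_a$, the law of $B|_{[a,t]}$ is proportional to $e^{U_a}P_{B_a}$. Let $\widetilde B$ agree with $B$ up to time $a$ and then continue as an independent Brownian motion. By Jensen's inequality,
\[
K_n=\be U_a(B)-\be\log E_{B_a}e^{U_a}\le\be U_a(B)-\be U_a(\widetilde B).
\]
On $[a-1,t]$ we have $K(\widetilde B)\le K(B)=K_{n+1}$. Thus \eqref{D} and \eqref{Hshort} give
\[
K_n\le\tfrac12K_{n+1}+Cn .
\]
Since $K_t\le Ct$, the second claim follows by downward induction on $n$.
\end{proof}

\section{Localization under long memory}\label{sec:loc}

\subsection{Statement of the results}
The following theorem holds in every dimension, and it involves no condition on the strength of the noise.

\begin{theorem}\label{thm:loc}
Assume Hypothesis \ref{hyp} and $\int_0^\infty\gamma(t)\,dt=\infty$. Fix $A$, and for each $t$ choose boundary data of size $A$.
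\begin{itemize}
\item[(i)] \emph{(One corridor.)} We have
\begin{equation}\label{corridor}
\lim_{r\to\infty}\ \limsup_{t\to\infty}\ \frac1t\int_0^t\bp\big(|B_s-B'_s|>r\big)\,ds=0 .
\end{equation}
\item[(ii)] \emph{(One island.)} If $r_t/(\log t)^{2/\beta}\to\infty$, then $\sup_z\M_t(|f_t-z|\le r_t)\to1$ in probability.
\item[(iii)] \emph{(Roughness.)} For every $\lambda>0$ we have $\sup_{b\in\R}\bp(b\le\log Z_t\le b+\lambda)\to0$.
\end{itemize}
Suppose that $\gamma(t)=c|t|^{-\beta}$, and let $\kappa=\frac{1-\beta}{6-2\beta}$. Then the upper limit in \eqref{corridor} is at most $C(\log r)^{-\kappa}$ for $r\ge2$, and the supremum in \emph{(iii)} is at most $C(1+\lambda)(\log t)^{-\kappa}$.
\end{theorem}

By averaging over $B'$, statement (i) provides a single path, depending on the noise, around which the polymer is confined to a tube of radius $r$ for most of the time. By (D1), statement (iii) applies to $\log u(t,x)$ with $u_0=1$. By (D2), statement (ii) has the following form for the solution of \eqref{she}.

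\begin{corollary}\label{cor:island}
Under the assumptions of Theorem \ref{thm:loc}, let $u_0\ge0$ be bounded, continuous and nonzero. Let $1\le R_t\le t^{A'}$ for some fixed $A'$, or let $R_t=\infty$ if $u_0$ has compact support. If $r_t/(\log t)^{2/\beta}\to\infty$, there are random points $x_t$ such that
\[
\frac{\int_{|x-x_t|\le r_t}u(t,x)e^{-|x|/R_t}\,dx}{\int_{\R^d}u(t,x)e^{-|x|/R_t}\,dx}\longrightarrow1\qquad\text{in probability.}
\]
\end{corollary}

\subsection{Pauses of the polymer}\label{sec:pause}
Fix $\ep\in(0,1/2]$. By \eqref{G} and long memory, there is a smallest $T\in\{1,2,4,\dots\}$ with $G(T)\ge\ep^{-4}$. This is the only place where long memory is used. Set
\[
\delta=\sqrt\ep,\qquad q=\big\lceil e^{2T/\ep^2}\big\rceil,\qquad \ell=4Tq .
\]
We consider integers $n=N\ell$ such that
\begin{equation}\label{nrange}
N\ge\log t,\qquad(\log t)^{2/\beta}\le n\le t-1,
\end{equation}
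and we put $a=t-n$. Constants below do not depend on $\ep$ or $n$. By Proposition \ref{prop:KL} and \eqref{D},
\begin{equation}\label{speed}
K_{n+1}\le Cn,\qquad\sum_{i=a}^{t-1}\be\big[D_i(B)+D_i(B)^2\big]\le Cn .
\end{equation}

Divide $[a,t]$ into $N$ \emph{blocks} of length $\ell$, and divide each block into $q$ \emph{windows} of length $4T$. Denote the windows by $I_j=[t_j,t_{j+1}]$. We say that a path $f$ \emph{pauses} in $I_j$ if it belongs to
\[
A_j=\big\{|f_s-f_{t_j}|\le\delta\ \text{ for all }s\in[t_j,t_j+3T]\big\}.
\]

\begin{lemma}\label{lem:pause}
The expected number of blocks in which $B$ has no pause is at most $C\ep N$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the $\sigma$-field generated by $W$, by $B|_{[0,a]}$ and by the points $x_j=B_{t_j}$. Let $P^j$ be the law of the Brownian bridge on $I_j$ from $x_j$ to $x_{j+1}$. Given $\Sigma$, the pieces $B|_{I_j}$ are independent, with laws proportional to $e^{H_{I_j}}P^j$. Define
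\[
b_j=-\log P^j(A_j),\qquad c_j=-\log\bp(B\in A_j\mid\Sigma).
\]

\smallskip\noindent\textit{Step 1: The cost of a pause for the bridge.}
We have
\[
P^j(A_j)=\frac{E_{x_j}\big[\1_{A_j}\,p_T(x_{j+1}-f_{t_j+3T})\big]}{p_{4T}(x_{j+1}-x_j)}\ge P_{x_j}(A_j)\,e^{-1-|x_{j+1}-x_j|^2/T}.
\]
The Brownian small ball estimate gives $P_{x_j}(A_j)\ge e^{-CT/\delta^2}$. Also $|x_{j+1}-x_j|^2/T$ is at most four times the sum of the $D_i(B)^2$ over the window. By \eqref{speed},
\begin{equation}\label{bj}
\sum_j\be\,b_j\le Cn/\ep .
\end{equation}

\smallskip\noindent\textit{Step 2: The cost of a pause for the polymer.}
Let $\widetilde B$ agree with $B$ up to time $a$ and, given $\Sigma$, have independent pieces on the windows with laws $P^j(\,\cdot\mid A_j)$. Passing from a path to the points $x_j$ decreases relative entropy. So the chain rule gives, on $[a-1,t]$,
\[
K(\widetilde B)\le K_{n+1}+\sum_j\be\,b_j\le Cn/\ep .
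\]
Nonnegativity of relative entropy and Jensen's inequality give, respectively,
\[
\log\int e^{H_{I_j}}dP^j\le\be[H_{I_j}(B)\mid\Sigma],\qquad
\log\int_{A_j}e^{H_{I_j}}dP^j\ge-b_j+\be[H_{I_j}(\widetilde B)\mid\Sigma].
\]
The difference of the two left sides is $c_j$. We sum over $j$, and use \eqref{bj} together with \eqref{Hshort} for both $B$ and $\widetilde B$:
\begin{equation}\label{cj}
\sum_j\be\,c_j\le\be H_{[a,t]}(B)-\be H_{[a,t]}(\widetilde B)+\sum_j\be\,b_j\le Cn/\ep .
\end{equation}

\smallskip\noindent\textit{Step 3: Independent trials.}
Call a block good if at least half of its windows satisfy $c_j\le T/\ep^2$. This property is $\Sigma$-measurable. In a block which is not good, the $c_j$ add up to at least $\ell/(8\ep^2)$. By \eqref{cj}, the expected number of such blocks is at most $C\ep N$. Given $\Sigma$, a good block contains no pause with probability at most
\[
\big(1-e^{-T/\ep^2}\big)^{q/2}\le\exp\big(-\tfrac12e^{T/\ep^2}\big)\le\ep .\qedhere
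\]
\end{proof}

\subsection{Integration by parts along the pauses}
For a path $f$ and a block $k\in\{1,\dots,N\}$, let $\tau_k$ be the left endpoint of the first window of the block in which $f$ pauses. If there is none, let $\tau_k$ be the left endpoint of the block. Put $y_k=\delta\lfloor f_{\tau_k}/\delta\rfloor$ and $\Xi(f)=(\tau_k,y_k)_{k\le N}$. The function
\[
h_f(s,x)=\sum_{k=1}^N\1_{[\tau_k+T,\,\tau_k+2T]}(s)\,p_1(x-y_k)
\]
depends on $f$ only through the discrete label $\Xi(f)$.

We shall integrate by parts in the component $\overline W=\sum_{2^m\le T}W_m$ of the noise. Its time covariance $\overline\gamma$ is supported in $[-T,T]$ and has integral $G(T)$. Let
\[
v=T\,G(T)\,\Lambda_1(0),\qquad\chi_k=\overline\gamma*\1_{[\tau_k+T,\,\tau_k+2T]}.
\]
The function $\chi_k$ is nonnegative, is supported in $[\tau_k,\tau_k+3T]$, and has integral $TG(T)$. For fixed $f$, the $N$ terms of $\overline W(h_f)$ are independent and each has variance at most $v$. The covariance of $\overline W(h_f)$ with $H_{[0,t]}(f')$ equals $Nv\,\cO(f,f')$, where
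\begin{equation}\label{O}
\cO(f,f')=\frac1{Nv}\sum_{k=1}^N\int\chi_k(s)\,\Lambda_1(f'_s-y_k)\,ds\ \in[0,1].
\end{equation}
In this formula $\chi_k$ and $y_k$ are computed from $f$.

\begin{lemma}\label{lem:overlap}
We have
\begin{equation}\label{O1}
\be\big[1-\cO(B,B')\big]\le C\ep .
\end{equation}
Moreover, for every $C^1$ function $\phi:\R\to[0,1]$ with bounded derivative,
\begin{equation}\label{O2}
\be\big[\phi'(\log Z_t)\,\cO(B,B')\big]\le C\ep .
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: The self-overlap.}
If $B$ pauses in block $k$, then $|B_s-y_k|\le(1+\sqrt d)\delta$ on the support of $\chi_k$. By \eqref{L1}, the $k$th integral in $\cO(B,B)$ is then at least $(1-C\ep)v$. Lemma \ref{lem:pause} gives
\begin{equation}\label{self}
\be\big[1-\cO(B,B)\big]\le C\ep .
\end{equation}

\smallskip\noindent\textit{Step 2: The entropy of the label.}
Each $\tau_k$ takes at most $q$ values. For the path $B$, Proposition \ref{prop:KL} and \eqref{speed} give $\be|y_1|\le t^C$ and $\sum_k\be|y_{k+1}-y_k|\le CN\ell$. Apply \eqref{lat} to $y_1/\delta$ and to each $(y_{k+1}-y_k)/\delta$, and use Jensen's inequality. Since $N\ge\log t$,
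\[
\Ent(\Xi(B))\le C\log t+CN\log(\ell/\delta)\le CNT/\ep^2 .
\]
By \eqref{selG} and the choice of $T$,
\begin{equation}\label{small}
\frac{\be|\overline W(h_B)|}{Nv}\le C\sqrt{\frac{T}{\ep^2v}}\le\frac C{\ep\sqrt{G(T)}}\le C\ep .
\end{equation}

\smallskip\noindent\textit{Step 3: Integration by parts.}
Write $F=\log Z_t$. Fix a value of the label, let $\Gamma$ be the set of paths having that label, and pick $f\in\Gamma$. The Cameron-Martin shift of $\overline W$ by $\lambda h_f$ adds the bounded function $\lambda Nv\,\cO(f,\cdot)$ to $H_{[0,t]}$. At $\lambda=0$, the derivatives of $F$ and of $\M_t(\Gamma)$ are therefore
\[
Nv\int\cO(f,\cdot)\,d\M_t
\qquad\text{and}\qquad
Nv\Big(\int_\Gamma\cO(f,\cdot)\,d\M_t-\M_t(\Gamma)\int\cO(f,\cdot)\,d\M_t\Big).
\]
We apply Gaussian integration by parts to $\be[\overline W(h_f)\phi(F)\M_t(\Gamma)]$ and sum over the labels. The sum converges absolutely by \eqref{small}, and we obtain
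\begin{equation}\label{ibp}
\frac{\be[\phi(F)\overline W(h_B)]}{Nv}
=\be\big[\phi(F)\big(\cO(B,B)-\cO(B,B')\big)\big]+\be\big[\phi'(F)\,\cO(B,B')\big].
\end{equation}
Taking $\phi=1$ and using \eqref{self} and \eqref{small} proves \eqref{O1}. For general $\phi$, the first term on the right of \eqref{ibp} is at least $-\be[1-\cO(B,B)]$. So \eqref{self} and \eqref{small} also give \eqref{O2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
By Hypothesis \ref{hyp}(c), there is $r_0$ such that $\Lambda_1(x)\le\Lambda_1(0)/2$ for $|x|>r_0$. Say that the two paths \emph{meet} in block $k$ if $|B'_s-y_k|\le r_0$ for some time $s$ in this block, where $y_k$ is computed from $B$. A block with no meeting contributes at most $1/(2N)$ to $\cO(B,B')$. By \eqref{O1},
\begin{equation}\label{meet}
\be\big[\text{number of blocks with no meeting}\big]\le C\ep N .
\end{equation}

\smallskip\noindent\textit{Step 1: Proof of (i).}
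Fix $\ep$, and let $n$ be the largest multiple of $\ell$ not exceeding $t-1$. Then \eqref{nrange} holds for large $t$. Throughout a block in which the paths meet we have
\[
|B_s-B'_s|\le C+2\sum_i\big(D_i(B)+D_i(B')\big),
\]
where the sum runs over the block. By \eqref{speed}, the mean of the right side, averaged over all blocks, is at most $C\ell$. Markov's inequality and \eqref{meet} give
\begin{equation}\label{rate}
\frac1t\int_0^t\bp(|B_s-B'_s|>r)\,ds\le C\ep+\frac{C\ell}r+\frac{\ell}t .
\end{equation}
Now let $t\to\infty$, then $r\to\infty$, then $\ep\to0$.

\smallskip\noindent\textit{Step 2: Proof of (ii).}
Fix $\ep$, and let $n$ be the smallest multiple of $\ell$ which is at least $(\log t)^{2/\beta}$. Since $2/\beta>1$, condition \eqref{nrange} holds for large $t$. By \eqref{meet}, the paths meet in some block with probability at least $1-C\ep$. On that event $|B_t-B'_t|\le C+2\sum_{i=a}^{t-1}(D_i(B)+D_i(B'))$. Hence
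\[
\bp(|B_t-B'_t|>r_t)\le C\ep+Cn/r_t ,
\]
and so the left side tends to zero. We conclude by noting that
\[
\sup_z\M_t(|f_t-z|\le r_t)\ge\M_t^{\otimes2}(|f_t-f'_t|\le r_t).
\]

\smallskip\noindent\textit{Step 3: Proof of (iii).}
Take $n$ as in Step 1. Choose a nondecreasing $\phi$ in Lemma \ref{lem:overlap} with $\phi'=1/(2\lambda)$ on $[b,b+\lambda]$. Then
\begin{equation}\label{anti}
\bp(b\le\log Z_t\le b+\lambda)\le2\lambda\,\be\big[\phi'(\log Z_t)\cO(B,B')\big]+\be\big[1-\cO(B,B')\big]\le C(1+\lambda)\ep .
\end{equation}
This holds uniformly in $b$, for each $\ep$ and all large $t$.

\smallskip\noindent\textit{Step 4: The rates.}
If $\gamma(t)=c|t|^{-\beta}$, then $G(T)=c'T^{1-\beta}$. Thus $T\le C\ep^{-4/(1-\beta)}$, and
\[
\log(\ell/\ep)\le CT/\ep^2\le C\ep^{-1/\kappa}.
\]
We may suppose that $r$ and $t$ are large. In \eqref{rate} take $\ep=C'(\log r)^{-\kappa}$, with $C'$ so large that $\ell/r\le\ep$. In \eqref{anti} take $\ep=C'(\log t)^{-\kappa}$, with $C'$ so large that $\ell\le\sqrt t$, which ensures \eqref{nrange}.
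\end{proof}

\section{Weak disorder under short memory}\label{sec:weak}

\subsection{Statement of the result}
Parts (b) and (c) of Hypothesis \ref{hyp} are not needed for the next theorem. We take $\psi=0$, and $\nu$ is an arbitrary probability measure.

\begin{theorem}\label{thm:weak}
Let $1\le p<\alpha<d/2$. There is $\varrho_0=\varrho_0(d,p,\alpha)>0$ such that, if
\[
\varrho:=\|\gamma\|_{L^1(\R)}\big(\|\Lambda\|_\infty+\|\Lambda\|_p\big)\le\varrho_0,
\]
then the following statements hold.
\begin{itemize}
\item[(i)] We have $\be Z_t^2\le2(\be Z_t)^2$, and the family $(\log Z_t-\log\be Z_t)_t$ is tight.
\item[(ii)] For every $r>0$, the family $\big(\int_0^t\M_t^{\otimes2}(|f_s-f'_s|\le r)\,ds\big)_t$ is tight.
\item[(iii)] If $r_t=o(t^{\alpha/d})$, then $\sup_z\M_t(|f_t-z|\le r_t)\to0$ in probability.
\end{itemize}
\end{theorem}

For a noise which is white in time, this would be a computation on two independent Brownian motions. With time correlations, averaging over the noise makes each path attract itself. We must show that this self-attracting path is still transient in a strong sense.

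\subsection{The averaged polymer}
Since $\Lambda$ is bounded and nonnegative definite, we may take it continuous. For two paths $f,f'$, each defined on a bounded interval, set
\[
Q(f,f')=\iint\gamma(s-s')\Lambda(f_s-f'_{s'})\,ds\,ds',
\]
where we integrate over their respective domains. On paths of duration $\tau$ define
\[
\widehat P_\tau(df)=\widehat Z_\tau^{-1}e^{Q(f,f)/2}P_0(df),\qquad \widehat Z_\tau=E_0e^{Q(f,f)/2}=\be Z_\tau .
\]
We write $\widehat E_\tau$ for the corresponding expectation. The measure $\widehat P_\tau$ is invariant under the time reversal $f\mapsto f_{\tau-\cdot}-f_\tau$.

Cut a path into consecutive pieces $f^1,\dots,f^M$ of durations $\tau_1,\dots,\tau_M$. Since $Q\ge0$, we have $\widehat Z_{\tau_1+\dots+\tau_M}\ge\prod_i\widehat Z_{\tau_i}$. Therefore
\begin{equation}\label{cut}
\widehat P_{\tau_1+\dots+\tau_M}\le\exp\Big(\sum_{i<j}Q(f^i,f^j)\Big)\ \widehat P_{\tau_1}\otimes\dots\otimes\widehat P_{\tau_M},
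\end{equation}
where the product measure is the law of the concatenation of independent pieces.

Call a potential $V$ \emph{admissible} on an interval $I$ if
\[
V(s,x)=\int_\R\gamma(s-s')\,(\Lambda*\rho_{s'})(x)\,ds',\qquad s\in I,
\]
where the $\rho_{s'}$ are nonnegative measures, of mass at most $2$ for $s'\in I$ and at most $3$ for $s'\notin I$. We write $V[f]=\int_IV(s,f_s)\,ds$. Such a potential satisfies
\begin{equation}\label{Vb}
0\le V\le3\varrho,\qquad\|V(s,\cdot)\|_p\le3\varrho .
\end{equation}
The class is invariant under translations and under time reversal. The two mass bounds are chosen so that it has the following closure property.

\smallskip\noindent\emph{(C)} Let $V$ be admissible on $I$, let $I'\subset I$ be an interval, and let $f'$ be a path on a part of $I\setminus I'$. Then $V(s,x)+\int\gamma(s-s')\Lambda(x-f'_{s'})\,ds'$ is admissible on $I'$.

\smallskip
Let $E^{0,y}_\tau$ denote expectation for the Brownian bridge of duration $\tau$ from $0$ to $y$. With suprema taken over the potentials admissible on $[0,\tau]$, define
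\[
\mathsf a(\tau)=\sup_V\widehat E_\tau e^{V[f]},\qquad
\mathsf q(\tau)=\sup_{V}\,\sup_{y\in\R^d}\ \frac{p_\tau(y)}{\widehat Z_\tau}\,E^{0,y}_\tau e^{Q(f,f)/2+V[f]} .
\]
Thus $\mathsf q(\tau)$ bounds the density of the endpoint under each measure $e^{V[f]}\widehat P_\tau(df)$.

We shall use the following inequality of Bobkov and Chistyakov \cite{BoC}, a consequence of the sharp form of Young's inequality. If $g$ is a bounded probability density on $\R^d$, its $M$-fold convolution satisfies
\begin{equation}\label{young}
\|g^{*M}\|_\infty\le(e/M)^{d/2}\|g\|_\infty .
\end{equation}

\begin{lemma}\label{lem:boot}
If $\varrho_0$ is small enough, then $\mathsf a(\tau)\le2$ for all $\tau>0$, and $\mathsf q(\tau)\le\tau^{-\alpha}$ for all $\tau\ge1$.
\end{lemma}

\begin{proof}
By \eqref{Vb} and the bound $Q(f,f)\le\varrho\tau$,
\begin{equation}\label{crude}
\mathsf a(\tau)\le e^{3\varrho\tau},\qquad\mathsf q(\tau)\le e^{4\varrho\tau}(2\pi\tau)^{-d/2}.
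\end{equation}

\smallskip\noindent\textit{Step 1: A bound on $\mathsf q$ gives a bound on $\mathsf a$.}
This step is a version of Khasminskii's lemma. Start from the identity
\[
e^{V[f]}=1+\int_0^\tau V(s,f_s)\exp\Big(\int_s^\tau V(s',f_{s'})\,ds'\Big)ds .
\]
For each $s$, apply \eqref{cut} with one cut at time $s$, and integrate over the second piece first. By (C) this costs a factor at most $\mathsf a(\tau-s)$. By \eqref{Vb} and H\"older's inequality, $\widehat E_sV(s,f_s)\le3\varrho\min(1,\mathsf q(s)^{1/p})$. Hence
\[
\mathsf a(\tau)\le1+3\varrho\int_0^\tau\min\big(1,\mathsf q(s)^{1/p}\big)\,\mathsf a(\tau-s)\,ds .
\]
Let $C_0=1+\int_1^\infty s^{-\alpha/p}ds$, which is finite because $\alpha>p$. If $3C_0\varrho<1$ and $\mathsf q(s)\le s^{-\alpha}$ on $[1,L]$, it follows that
\begin{equation}\label{afromq}
\sup_{\tau\le L}\mathsf a(\tau)\le(1-3C_0\varrho)^{-1}.
\end{equation}

\smallskip\noindent\textit{Step 2: A bound on $\mathsf a$ makes $\mathsf q$ decay.}
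We claim that for every integer $M\ge3$,
\begin{equation}\label{qrec}
\mathsf q(M\tau)\le\Big[(e/M)^{d/2}+M^2\big(\mathsf a(\tau)^M-1\big)\Big]\mathsf q(\tau).
\end{equation}
Let $V$ be admissible on $[0,M\tau]$, and cut the path into $M$ pieces of duration $\tau$. By \eqref{cut}, it suffices to bound the density at a point $x$ of the endpoint under $e^{X}\widehat P_\tau^{\otimes M}$, where
\[
X=\sum_iV[f^i]+\sum_{i<j}Q(f^i,f^j).
\]
This is a sum of at most $M^2$ nonnegative terms $Y$, each involving at most two pieces. The inequality $1-\prod_Ye^{-Y}\le\sum_Y(1-e^{-Y})$ gives
\[
e^X\le1+\sum_Y(e^Y-1)e^{X-Y}.
\]
By \eqref{young}, the constant $1$ contributes at most $(e/M)^{d/2}\mathsf q(\tau)$ to the density.

Now fix a term $Y$, and choose a piece $f^k$ which is not involved in $Y$. Lay out $f^1,\dots,f^{k-1}$ forward from $0$, and lay out $f^M,\dots,f^{k+1}$ backward from $x$. The piece $f^k$ must join the free ends of these two chains. By (C), integrating over $f^k$ together with all the terms of $X$ which involve it costs a factor at most $\mathsf q(\tau)$.

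Let $X'$ be the sum of the remaining terms, among which is $Y$. Then $(e^Y-1)e^{X'-Y}\le e^{X'}-1$. We integrate $e^{X'}$ over the other pieces one at a time, always taking a piece at the free end of a chain. By (C) and time reversal, each integration costs at most $\mathsf a(\tau)$. So the term $Y$ contributes at most $\mathsf q(\tau)(\mathsf a(\tau)^{M-1}-1)$. This proves \eqref{qrec}.

\smallskip\noindent\textit{Step 3: Induction over scales.}
Since $\alpha<d/2$, we can fix $M\ge3$ with $(e/M)^{d/2}\le\frac12M^{-\alpha}$. Then choose $\varrho_0$ so small that
\[
e^{4\varrho_0M}\le(2\pi)^{d/2},\qquad 3C_0\varrho_0\le\tfrac12,\qquad M^2\big((1-3C_0\varrho_0)^{-M}-1\big)\le\tfrac12M^{-\alpha}.
\]
By \eqref{crude}, $\mathsf q(\tau)\le\tau^{-\alpha}$ on $[1,M]$. If this bound holds on $[1,L]$ with $L\ge M$, then \eqref{afromq} and \eqref{qrec} extend it to $[1,ML]$. So it holds on $[1,\infty)$, and \eqref{afromq} gives $\mathsf a\le2$.
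\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Let $\widehat E^{\otimes2}$ denote expectation for two independent paths with law $\widehat P_t$, translated by independent points of law $\nu$. For every $\Phi\ge0$, averaging over the noise gives
\begin{equation}\label{two}
\be\Big[\frac{Z_t^2}{\widehat Z_t^2}\int\Phi\,d\M_t^{\otimes2}\Big]=\widehat E^{\otimes2}\big[\Phi(f,f')\,e^{Q(f,f')}\big].
\end{equation}
Given $f'$, both $Q(f,f')$ and $2Q(f,f')$ have the form $V[f]$ with $V$ admissible. By Lemma \ref{lem:boot}, the expression \eqref{two} is at most $2$ for $\Phi=1$ and also for $\Phi=Q$.

\smallskip\noindent\textit{Step 1: Proof of (i).}
The case $\Phi=1$ is the second moment bound, and it controls the upper tail of $\log Z_t$. For the lower tail we use Talagrand's argument, as in \cite{CH}. The Paley-Zygmund inequality gives $\bp(Z_t\ge\widehat Z_t/2)\ge1/8$. By Markov's inequality and the case $\Phi=Q$, the event
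\[
\Omega_t=\Big\{Z_t\ge\widehat Z_t/2,\ \int Q\,d\M_t^{\otimes2}\le128\Big\}
\]
has probability at least $1/16$. Take a noise in $\Omega_t$ and shift it by a Cameron-Martin vector of norm at most $\lambda$. By the Jensen and Cauchy-Schwarz inequalities, this lowers $\log Z_t$ by at most $\lambda(\int Q\,d\M_t^{\otimes2})^{1/2}\le12\lambda$. The Gaussian isoperimetric inequality therefore gives
\[
\bp\big(\log Z_t<\log\widehat Z_t-\log2-12\lambda\big)\le Ce^{-\lambda^2/4},
\]
uniformly in $t$. This proves (i).

\smallskip\noindent\textit{Step 2: Proof of (ii) and (iii).}
Let $1\le s\le t$ and $\Phi=\1\{|f_s-f'_s|\le r\}$. On the right of \eqref{two}, fix $f'$ and $f_0$, cut $f$ at time $s$, and integrate over the second piece first. By \eqref{cut}, (C) and Lemma \ref{lem:boot},
\[
\be\Big[\frac{Z_t^2}{\widehat Z_t^2}\,\M_t^{\otimes2}(|f_s-f'_s|\le r)\Big]\le Cr^ds^{-\alpha}.
\]
Since $\alpha>1$ and $\widehat Z_t/Z_t$ is tight, integration over $s$ proves (ii). For (iii), take $s=t$ and use
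\[
\sup_z\M_t(|f_t-z|\le r_t)^2\le\M_t^{\otimes2}(|f_t-f'_t|\le2r_t).\qedhere
\]
\end{proof}

\subsection{The phase diagram}
We now restore the intensity $\theta$ in \eqref{she} and combine the two theorems.

\begin{theorem}\label{thm:phase}
Let $d\ge3$. Assume Hypothesis \ref{hyp}, with $\Lambda\in L^\infty\cap L^p$ for some $1\le p<d/2$. Let $u_0=1$, and consider the polymer with data \emph{(D1)}. The following statements are equivalent.
\begin{itemize}
\item[(a)] $\int_0^\infty\gamma(t)\,dt=\infty$.
\item[(b)] For every $\theta>0$, the polymer has the corridor property \eqref{corridor}.
\item[(c)] For every $\theta>0$, its endpoint has the one island property of Theorem \ref{thm:loc}\emph{(ii)}.
\item[(d)] For every $\theta>0$ and all constants $(c_t)$, the family $(\log u(t,0)-c_t)_t$ fails to be tight.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:loc}, (a) implies (b), (c) and (d). If (a) fails, Theorem \ref{thm:weak} applies for small $\theta$. Its parts (ii), (iii) and (i) contradict (b), (c) and (d), respectively.
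\end{proof}

\begin{remark}
For $\gamma(t)=(1+|t|)^{-b}$ and a bounded integrable $\Lambda$, a weak disorder phase exists in dimension $d\ge3$ if and only if $b>1$. Power counting gives the condition $b>2-d/2$, and so it errs on the whole range $\max(0,2-d/2)<b\le1$.
\end{remark}

\begin{remark}
Let us point out what is not proved here. The corridor has bounded width, but for the island at the final time we obtain only a polylogarithmic radius. The logarithmic rates in Theorem \ref{thm:loc} are not claimed to be optimal. Finally, the argument does not cover the Skorohod version of \eqref{she}. There the Wick correction penalizes a pause by an amount comparable to the variance $v$ of the energy it collects.
\end{remark}

\end{document}
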